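\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\qtr}{qtr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\ev}{\mathrm{ev}}
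\newcommand{\coev}{\mathrm{coev}}

\begin{document}

\title{\textsc{Green rings and dimensions for finite tensor categories and quantum groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the semisimplification of any finite ribbon category has a ribbon
tensor functor to a fusion category. The same holds for the comodules over a
quantized coordinate Hopf algebra at a root of unity, and this gives the form
of its Green ring modulo negligible comodules. In characteristic zero we
identify the blocks of a nonsemisimple modular category with the characters of
its Grothendieck ring, and we prove that the Frobenius-Perron dimensions in
every finite tensor category are cyclotomic integers.
\end{abstract}

Let $\C$ be a finite ribbon category, or the category of finite-dimensional
comodules over the quantized coordinate Hopf algebra $\Bbbk_\zeta[G]$ at a
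root of unity. For $G=SL(2)$ and $\zeta$ of odd order $\ell$ in characteristic
zero, Chin [Ch] listed the indecomposable comodules by means of string
coalgebras. From the list he found that each noninjective indecomposable is a
syzygy of a simple comodule, that the quantum dimensions in a block are
integer multiples of a single number, and that the stable Green ring is
\[
\mathbb{Z}[x]/(U_{\ell-1}(x/2))\otimes\mathbb{Z}[y,w^{\pm1}],
\]
where $U_{\ell-1}$ is a Chebyshev polynomial. The first factor is a fusion
ring with cyclotomic characters, and the second is the representation ring of
$SL(2)\times\mathbb{G}_m$. In general $\C$ is wild and there is no such list.
In this article we show that these phenomena persist with no hypothesis on the
representation type.

The replacement for the stable Green ring is the \textit{reduced Green ring},
in which the indecomposables of quantum dimension zero are set equal to zero.
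For $SL(2)$ the two rings agree [Ch]. The reduced Green ring was introduced
for finite groups in [BC]. It is the Grothendieck ring of the
\textit{semisimplification} $\Cb$ of [BW], which usually has continuous
families of simple objects. Our first result is that only a finite part of
$\Cb$ is truly braided. Every simple object of $\Cb$ is a summand of
$T\otimes S$, where $T$ has trivial double braiding with all of $\Cb$ and $S$
is one of finitely many simple objects of $\C$ (Theorem \ref{finite}).
Moreover \textit{there is a ribbon tensor functor from $\Cb$ to a ribbon
fusion category} (Theorem \ref{fusion}). For finite $\C$, the principal block
becomes a symmetric tensor subcategory of $\Cb$ and the other blocks become
its cosets (Theorem \ref{cosets}). These results hold in every characteristic.

Semisimplifications were computed for finite groups and for a quantum Borel
subalgebra of rank one in [EO2]. For quantum groups, fusion categories are
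obtained from tilting modules [And], and Gruber [Gru] used tilting modules to
show that the principal block is closed under tensor products modulo a certain
ideal. The problem of extracting fusion categories from other
finite-dimensional Hopf algebras is discussed in [AAGTV]. Our construction
does this for every finite-dimensional ribbon Hopf algebra, and needs no
tilting modules. The idea is to apply the semisimplification functor to the
coefficient coalgebra of $\C$, which is a Hopf algebra in $\C$.

Our second group of results concerns characteristic zero. We show that the
blocks of a modular category, semisimple or not, correspond bijectively to the
characters of its Grothendieck ring (Theorem \ref{linkage}). These characters
take values in the cyclotomic field generated by the eigenvalues of the twist
(Theorem \ref{cyclo}). It follows that \textit{the Frobenius-Perron dimension
of any object of any finite tensor category in characteristic zero is a
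cyclotomic integer} (Theorem \ref{fp}). No braiding or pivotal structure is
assumed in this last statement.

For semisimple categories, cyclotomy is due to de Boer and Goeree [dBG], Coste
and Gannon [CG], and Etingof, Nikshych and Ostrik [ENO1], and the field was
identified by Ng and Schauenburg [NS]. As far as we know the nonsemisimple
case was open; see [OU] for a recent example to which it applies. Our use of
rotation operators is modelled on the Frobenius-Schur indicators of [NS]. The
place of the $S$-matrix is taken by a form on the span of the projective
classes, whose importance was recognized in [La], [CW] and [GR].

The article is arranged as follows. We recall the coefficient Hopf algebra in
1.1, prove the finiteness theorem in 1.2, construct the fusion category in 1.3
and treat blocks in 1.4. Section 2 begins with the form on projective classes
in 2.1. Blocks are matched with characters in 2.2, and cyclotomy is proved in
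2.3 and 2.4. In section 3 we return to $\Bbbk_\zeta[G]$. Under the usual
restrictions on $\ell$ we obtain the analogue of the displayed factorization
for every simple $G$.

\bigskip

\textbf{Notation} The base field $\Bbbk$ is algebraically closed. Tensor
categories and tensor functors are as in [EGNO]; thus the categories are
abelian and rigid, and the functors are exact and faithful. For a ribbon
tensor category $\C$ we write

\bigskip

$c$, $\theta$ the braiding and the twist

$\mu_{X,Y}=c_{Y,X}c_{X,Y}$ the monodromy

$\qtr$, $\qdim$ the quantum trace and dimension ($\Tr$ is the ordinary trace)

$\coev_X:\one\to X\otimes X^*$, $\coev'_X:\one\to X^*\otimes X$ the coevaluations

$\Gr(\C)$ the Grothendieck ring, and $\Gr_\Bbbk(\C)=\Gr(\C)\otimes\Bbbk$

$\End(\mathrm{Id})$ the algebra of natural endomorphisms of the identity functor.

\bigskip

An object $X$ is \textit{transparent} if $\mu_{X,Y}=1$ for all $Y$. We say
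that $\C$ has \textit{moderate growth} if for each $X$ the length of
$X^{\otimes n}$ grows at most exponentially. Finite tensor categories and
categories of finite-dimensional comodules have moderate growth. If
$\varphi\in\End(X)$ has generalized eigenspaces $X_a$, $a\in\Bbbk$, we put
\[
[\varphi]=\sum_a a[X_a]\in\Gr_\Bbbk(\C).
\]
When a simple object $S$ has a projective cover $P_S$, the coefficient of
$[S]$ in $[\varphi]$ is the trace of $\varphi$ on $\Hom(P_S,X)$.

\section{Semisimplification}

In this section $\C$ is a ribbon tensor category and the characteristic is
arbitrary.

\subsection{Coends and finite monodromy}

Let $\LL=\int^{X}X^*\otimes X$ be the coend of $\C$. It is an ind-object, with
universal dinatural morphisms $i_X:X^*\otimes X\to\LL$ that play the role of
coefficient maps. If $\C$ is finite, then $\LL$ is an object of $\C$. We
recall the following from [Maj] and [Ly] (see also [BV]).

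\begin{enumerate}
\item[C1] $\LL$ is a coalgebra, the image of each $i_X$ is a subcoalgebra, and
\[
\delta_X=(1\otimes i_X)(\coev_X\otimes1):X\to X\otimes\LL
\]
is a coaction, natural in $X$. The map $z\mapsto(1\otimes z)\delta$ identifies
$\Hom(\LL,\one)$ with $\End(\mathrm{Id})$.

\item[C2] $\LL$ is a Hopf algebra, with product $m$ and unit $\eta=i_\one$,
such that $\delta_{X\otimes Y}$ is the tensor product of the coactions
$\delta_X$ and $\delta_Y$. Thus $m(i_X\otimes i_Y)$ is $i_{X\otimes Y}$
preceded by the braiding of $X^*\otimes X$ past $Y^*$. The antipode carries
the image of $i_X$ to that of $i_{X^*}$.

\item[C3] There is a Hopf pairing $\omega:\LL\otimes\LL\to\one$ with
\[
\omega(i_X\otimes i_Y)=(\ev_X\otimes\ev_Y)(1\otimes\mu_{X,Y^*}\otimes1).
\]
\end{enumerate}

The \textit{character} of $\varphi\in\End(X)$ is
\[
\chi(\varphi)=i_X(1\otimes\varphi)\coev'_X:\one\to\LL,
\]
and we write $\chi(X)$ when $\varphi=1$. It is the partial quantum trace of
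$\delta_X\varphi$ over $X$. Such traces are additive on filtrations of $X$
stable under $\varphi$ ([EGNO, 4.7], [Sh1]), so $\chi(\varphi)$ depends only
on $[\varphi]$. In this way we get an algebra map
$\chi:\Gr_\Bbbk(\C)\to\Hom(\one,\LL)$. For $z\in\Hom(\LL,\one)$ we have
$z\chi(X)=\qtr(z_X)$.

\begin{description}
\item[Definition] Let $R\subseteq\LL$ be the largest subobject such that
$\omega$ vanishes on $R\otimes\LL$. We say that $\C$ has \textbf{finite
monodromy} if $\LL/R$ has finite length. In that case we put $L=\LL$ if $\C$
is finite, and $L=\LL/R$ otherwise.
\end{description}

Finite ribbon categories have finite monodromy. For a second example, let $\C$
consist of the finite-dimensional comodules over a coribbon Hopf algebra with
braiding form $r$. The Hopf algebra is then the underlying space of $\LL$, and
$\omega$ is the convolution product $r_{21}*r$ with an antipode in one
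argument. Hence $\C$ has finite monodromy whenever $r$ has finite rank.

We keep the symbols $i_X$, $\delta_X$, $\chi$ for the composites with
$\LL\to L$.

\begin{lemma}\label{mon}
Suppose that $\C$ has finite monodromy. Then $L$ is a Hopf algebra in $\C$.
For each $Y$ there is a morphism $a_Y:L\otimes Y\to Y$ such that
$a_Y(\eta\otimes1)=1$ and $\mu_{X,Y}=(1\otimes a_Y)(\delta_X\otimes1)$ for all
$X$.
\end{lemma}

\begin{proof}
The radical of a Hopf pairing is a Hopf ideal, which gives the first claim.
Write $Y=V^*$ and put
$a_Y=(\omega\otimes1)(1\otimes i_V\otimes1)(1\otimes1\otimes\coev_V)$. This
morphism vanishes on $R\otimes Y$. The formula for $\mu_{X,Y}$ is C3 rewritten
by duality, and the case $X=\one$ gives $a_Y(\eta\otimes1)=1$.
\end{proof}

\subsection{The finiteness theorem}

A morphism $f:X\to Y$ is \textit{negligible} if $\qtr(gf)=0$ for all
$g:Y\to X$. The quotient $\Cb$ of $\C$ by the negligible morphisms is a
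semisimple ribbon tensor category. Its simple objects correspond bijectively
to the indecomposables of $\C$ of nonzero quantum dimension, which we call
\textit{nonnegligible}, and the other indecomposables become zero ([BW],
[EO2]). The quotient functor $X\mapsto\overline X$ is full and preserves the
ribbon structure. It is not exact in general.

Assume that $\C$ has finite monodromy. Then $\overline L$ is a Hopf algebra in
$\Cb$, and by fullness the coactions $\delta_X$ are natural on $\Cb$. Let
\[
H\subseteq\overline L
\]
be the sum of the images, taken in $\Cb$, of the morphisms $i_X$. By C1 and C2
this is a Hopf subalgebra, and it coacts on every object of $\Cb$. It may be
smaller than $\overline L$.

For $X\in\Cb$ let $X^0$ be the sum of the simple subobjects $T$ with trivial
coaction, that is, with $\delta_T=1\otimes\eta$. By Lemma \ref{mon}, $X^0$ is
transparent in $\Cb$.

\begin{lemma}\label{integral}
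There is a morphism $\lambda:H\to\one$ with the following
properties.\newline
(a) For every $X\in\Cb$, $(1\otimes\lambda)\delta_X$ is the projection of $X$
onto $X^0$. In particular $\lambda\chi(X)=\qdim X^0$.\newline
(b) The algebra $\Hom(\one,H)$ is spanned by the characters $\chi(X)$, and the
form $(f,g)\mapsto\lambda(fg)$ on it is nondegenerate.
\end{lemma}

\begin{proof}
We use the existence of integrals for a Hopf algebra in a braided tensor
category ([Ly], [BKLT], [Ta]). It provides an invertible object $\alpha$ and a
morphism $\lambda:H\to\alpha$ such that
$(1\otimes\lambda)\Delta=\eta\otimes\lambda$ and the pairing
$\lambda m:H\otimes H\to\alpha$ is nondegenerate.

Put $p_X=(1\otimes\lambda)\delta_X:X\to X\otimes\alpha$. Coassociativity gives
\[
(\delta_X\otimes1)p_X=(1\otimes\eta\otimes1)p_X.
\]
Suppose that $X$ is simple and $p_X\neq0$. Then $p_X$ is an isomorphism,
because $X\otimes\alpha$ is simple. Hence $\delta_X$ is trivial and
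$p_X=1\otimes\lambda\eta$. This does occur for some simple $X$, since
$\lambda\neq0$ and $\lambda i_X=(\ev_X\otimes1)(1\otimes p_X)$. Therefore
$\lambda\eta\neq0$, and we may take $\alpha=\one$ and $\lambda\eta=1$. For
simple $X$ we now have $p_X=1$ if $\delta_X$ is trivial and $p_X=0$ if it is
not. This proves (a).

The object $H$ is a quotient of a finite sum of objects $X^*\otimes X$ with
$X$ simple, and $\Hom(\one,X^*\otimes X)$ is spanned by $\coev'_X$. Since
$\Cb$ is semisimple, the characters span $\Hom(\one,H)$. The $\one$-isotypic
component of $H$ is orthogonal under $\lambda m$ to the other components, so
$\lambda m$ is nondegenerate on it. This proves (b).
\end{proof}

\begin{theorem}\label{finite}
Let $\C$ have finite monodromy, and let $\mathcal Y$ be a family of objects
whose classes span $\Gr_\Bbbk(\C)$, for instance the simple objects. There are
$Y_1,\dots,Y_r\in\mathcal Y$ such that every simple object $X$ of $\Cb$
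satisfies
\[
\qdim(X\otimes\overline Y_i^{\,*})^0\neq0
\]
for some $i$. Consequently $X$ is a direct summand of $T\otimes\overline Y_i$
for a simple transparent object $T$ of $\Cb$.
\end{theorem}

\begin{proof}
The space $\Hom(\one,H)$ is finite-dimensional and is spanned by characters.
Characters are additive on exact sequences of $\C$. So we can choose
$Y_1,\dots,Y_r\in\mathcal Y$ such that the $\chi(Y_i^*)$ span $\Hom(\one,H)$.

The element $\chi(X)$ is nonzero, since its counit is $\qdim X$. By Lemma
\ref{integral} there is an $i$ with
\[
0\neq\lambda\bigl(\chi(X)\chi(Y_i^*)\bigr)=\qdim(X\otimes\overline Y_i^{\,*})^0.
\]
Let $T$ be a simple subobject of $(X\otimes\overline Y_i^{\,*})^0$. It is
transparent. Duality gives a nonzero morphism $T\otimes\overline Y_i\to X$,
which splits.
\end{proof}

\subsection{The fusion category}

Let $\E\subseteq\Cb$ be the full subcategory of transparent objects with
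trivial twist. It is a semisimple symmetric tensor category, and it has
moderate growth if $\C$ does.

Let $\V$ be the category $\mathrm{sVec}$ of finite-dimensional super vector
spaces in characteristic zero, and the Verlinde category $\mathrm{Ver}_p$ in
characteristic $p$. This is a symmetric fusion category, and we give it the
trivial twist. Every semisimple symmetric tensor category of moderate growth
has a symmetric tensor functor to $\V$. In characteristic zero this is
Deligne's theorem [De] (see [Co] for categories that are not finitely
generated), and in characteristic $p$ it is proved in [CEO]. We fix such a
functor $F_0:\E\to\V$. In characteristic zero it identifies $\E$ with
$\Rep(\mathcal G,\epsilon)$, the category of representations of a linearly
reductive affine supergroup scheme $\mathcal G$ on which a fixed element
$\epsilon$ acts by parity.

\begin{theorem}\label{fusion}
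Let $\C$ be a ribbon tensor category of moderate growth with finite monodromy,
for instance any finite ribbon category. There is a ribbon fusion category
$\F$, containing $\V$ as a subcategory of transparent objects, and a ribbon
tensor functor
\[
F:\Cb\to\F
\]
extending $F_0$. Every simple object of $\F$ is a summand of $V\otimes F(X)$
for some simple $V\in\V$ and $X\in\Cb$.
\end{theorem}

\begin{proof}
We follow the construction of Brugui\`eres and M\"uger ([Br], [Mu1]). The point
is to show that the result is finite and semisimple.

Put $\D=\Cb\boxtimes\V$ and $\D_0=\E\boxtimes\V$. Extend $F_0$ to $\D_0$ by
$T\boxtimes V\mapsto F_0(T)\otimes V$. The functor
$T\mapsto\Hom(F_0(T),\one)$ is represented by a commutative algebra $A$ in the
ind-completion of $\D_0$. Since $A$ is transparent with trivial twist, the
free modules $F(X)=A\otimes X$, $X\in\D$, form a ribbon category, and $F$ is a
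faithful ribbon functor. Let $\F$ be the idempotent completion of this
category. We have
\begin{equation}\label{homs}
\Hom_\F(F(X),F(Y))=\Hom(X\otimes Y^*,A)=\Hom_\V(F_0(T),\one),
\end{equation}
where $T$ is the largest summand of $X\otimes Y^*$ lying in $\D_0$. These
spaces are finite-dimensional, so $\F$ is a Krull-Schmidt category, with
$\End(\one)=\Bbbk$. Also $F(\D_0)$ is a full subcategory equivalent to $\V$,
and on $\D_0$ the functor $F$ is $F_0$.

We show first that $\F$ has finitely many indecomposables. By Theorem
\ref{finite} there is one object $Y$ such that every simple object of $\Cb$ is
a summand of $T\otimes Y$ with $T$ simple and transparent. The twist of such a
$T$ is $\pm1$, because $\theta_T^2$ is the twist on $T\otimes T^*$. If some
such $T_0$ has twist $-1$, replace $Y$ by $Y\oplus(T_0\otimes Y)$. As $T$ is a
summand of $(T\otimes T_0^*)\otimes T_0$, we may then always take $T\in\E$.
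Hence each indecomposable of $\F$ is a summand of $V\otimes F(Y)$ for one of
the finitely many simple objects $V$ of $\V$.

Next, every nonzero morphism in $\F$ with source $\one$ is a split
monomorphism. It is enough to check this when the target is $F(X)$ with $X$
simple. In that case (\ref{homs}) forces $X\in\D_0$, and the claim holds
because $\V$ is semisimple. There are two consequences. By duality, any tensor
ideal of $\F$ containing a nonzero morphism contains the identity of $\one$.
Also $\one$ is a summand of $U\otimes U^*$ whenever $U\neq0$.

It remains to show that the radical of $\F$ is zero. For this we use a
Perron-Frobenius argument of the kind found in [KMMZ]. The split Grothendieck
ring of $\F$ has finite rank, and it is transitive, since $U'$ is a summand of
$U\otimes U^*\otimes U'$. So it has a positive character $\FP$. Moreover there
are real numbers $r_U>0$, indexed by the indecomposables, such that
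$\varrho=\sum r_U[U]$ satisfies $\varrho[W]=\FP(W)\varrho$ for all $W$ [EGNO,
3.3].

Any morphism $f$ of $\F$ is the direct sum of an isomorphism and a morphism
$f_0$ in the radical. Let $\nu(f)$ be the value of $\FP$ on the source of
$f_0$. This is well defined, since that source is the kernel of $f$ in
$\F/\mathrm{rad}$. The function $\nu$ is additive on direct sums, and
\begin{equation}\label{nu}
\nu(f\otimes1_W)\leq\FP(W)\,\nu(f),
\end{equation}
with equality exactly when $f_0\otimes1_W$ lies in the radical. The equation
for $\varrho$ gives
\[
\sum_Ur_U\,\nu(f\otimes1_U\otimes1_W)=\FP(W)\sum_Ur_U\,\nu(f\otimes1_U).
\]
By (\ref{nu}) applied to each $f\otimes1_U$, equality holds term by term.
Taking $U=\one$, we see that equality always holds in (\ref{nu}). Thus the
radical is a tensor ideal. It does not contain the identity of $\one$, so it
is zero. Hence $\F$ is a fusion category, and the restriction of $F$ to $\Cb$
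is the required functor.
\end{proof}

\begin{remark}
Some finiteness hypothesis is needed. For quantum $SL(2)$ at a generic
parameter the twist has infinitely many eigenvalues, so there is no ribbon
tensor functor to a fusion category.
\end{remark}

\subsection{Blocks and quantum dimension}

Let $\C$ be finite. Then $\End(\mathrm{Id})$ is a product of local algebras,
one for each block. Each of its elements therefore has a single eigenvalue on
the objects of a given block. The \textit{principal block} is the block of
$\one$.

\begin{theorem}\label{cosets}
Let $\C$ be a finite ribbon category and let $X$, $X'$ be nonnegligible
indecomposables.\newline
(a) $X$ lies in the principal block if and only if $\overline X$ has trivial
coaction. The image of the principal block in $\Cb$ is a tensor subcategory of
$\E$.\newline
(b) $X$ and $X'$ lie in the same block if and only if $X$ is a summand of
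$T\otimes X'$ for some $T$ in the principal block.\newline
(c) In characteristic zero, the quantum dimensions of the objects of any one
block are integer multiples of a single number.
\end{theorem}

\begin{proof}
Any morphism $z:H\to\one$ extends to $\overline L$ by semisimplicity, and then
lifts to $\Hom(L,\one)=\End(\mathrm{Id})$. It acts on $\overline X$ by the
scalar
\begin{equation}\label{scalar}
z\chi(X)/\qdim X,
\end{equation}
which therefore depends only on the block of $X$.

(a) Take $z=\lambda$. By Lemma \ref{integral} the scalar is $1$ if
$\overline X$ has trivial coaction and $0$ otherwise. It is $1$ for $X=\one$,
hence for all $X$ in the principal block. Conversely, if $\overline X$ has
trivial coaction, then every element of $\End(\mathrm{Id})$ acts on
$\overline X$ by the same scalar as on $\one$. Applying this to the idempotent
of the principal block shows that $X$ lies in that block. Applying it to
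$\theta$ shows that $\overline X\in\E$. Finally, the objects with trivial
coaction are closed under tensor products and duals.

(b) If $T$ is in the principal block, then the coaction on
$\overline T\otimes\overline{X'}$ is $1\otimes\delta_{X'}$. The idempotent of
the block of $X'$ thus acts as the identity on
$\overline T\otimes\overline{X'}$, which gives one implication.

For the other, suppose that $X$ and $X'$ lie in the same block. By Theorem
\ref{finite} there is a simple $Y\in\Cb$ with
$\qdim(\overline X\otimes Y^*)^0\neq0$. Apply (\ref{scalar}) to
$z=\lambda m(1\otimes\chi(Y^*))$. We get
\begin{equation}\label{ratio}
\frac{\qdim(\overline{X'}\otimes Y^*)^0}{\qdim X'}
=\frac{\qdim(\overline X\otimes Y^*)^0}{\qdim X}\neq0.
\end{equation}
So there are $T_1$, $T_2$ with trivial coaction such that $\overline X$ is a
summand of $T_1\otimes Y$ and $\overline{X'}$ is a summand of $T_2\otimes Y$.
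Then $\overline X$ is a summand of $T_1\otimes T_2^*\otimes\overline{X'}$. The
assertion follows from (a) and the Krull-Schmidt theorem.

(c) The numerators in (\ref{ratio}) are quantum dimensions of objects of $\E$,
so they are superdimensions, hence integers. Thus any two nonzero quantum
dimensions of indecomposables in a block have rational ratio. The quantum
dimensions of the finitely many simple objects of the block therefore generate
a cyclic group, and $\qdim$ is additive on exact sequences.
\end{proof}

\section{The Grothendieck ring}

From now on $\Bbbk$ has characteristic zero. A \textit{modular category} is a
finite ribbon category for which $\omega$ is nondegenerate. It need not be
semisimple. In 2.1--2.3, $\C$ is modular.

\subsection{Projective classes}

For $\varphi\in\End(Y)$, let $\Phi(\varphi)_X\in\End(X)$ be the partial
quantum trace over $Y$ of $(1\otimes\varphi)\mu_{X,Y}$. It depends only on
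$[\varphi]$, and we obtain an algebra map
\[
\Phi:\Gr_\Bbbk(\C)\to\End(\mathrm{Id}).
\]
For a block $b$ let $\xi_b(y)$ be the eigenvalue of $\Phi(y)$ on $b$. Then
$\xi_b$ is a ring homomorphism $\Gr(\C)\to\Bbbk$, that is, a character of
$\Gr(\C)$. For the principal block it is $\qdim$. We need three known facts.

\begin{enumerate}
\item[M1] The map $\Psi:\Hom(\one,L)\to\End(\mathrm{Id})$,
$f\mapsto\omega(1\otimes f)$, is an algebra isomorphism with
$\Psi\chi(Y)=\Phi(Y^*)$. The map $\chi$ is injective on $\Gr_\Bbbk(\C)$ [Sh1].
Hence $\Phi$ is injective.

\item[M2] There is a \textit{modified trace} on the projective objects [GR].
This is a family of linear forms $t_P$ on $\End(P)$ with $t_P(gf)=t_Q(fg)$ for
$f:P\to Q$, $g:Q\to P$, such that $t_{P\otimes Y}$ is $t_P$ composed with the
partial quantum trace over $Y$. The forms $(f,g)\mapsto t_P(fg)$ on $\End(P)$
are nondegenerate. One obtains an invariant of framed oriented links colored
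by objects, at least one of them projective, by cutting open a projective
component and applying $t$. The result does not depend on the component chosen
[DGGPR].

\item[M3] The twist acts on each simple object by a root of unity [Et].
\end{enumerate}

Let $I\subseteq\Gr_\Bbbk(\C)$ be the ideal spanned by the classes of
projective objects. If $Q$ is projective and $\varphi\in\End(Q)$, then
$[\varphi]\in I$. The next lemma is a version of results in [CW] and [GR].

\begin{lemma}\label{form}
(a) The formula $s([P],[Q])=t_Q(\Phi(P)_Q)$ defines a nondegenerate symmetric
bilinear form on $I$.\newline
(b) If $Q$ is a projective object in the block $b$, then
$s(xy,[Q])=\xi_b(y)\,s(x,[Q])$ for all $x\in I$ and
$y\in\Gr_\Bbbk(\C)$.\newline
(c) For each block there is an $x\in I$ such that $\Phi(x)$ is nonzero on that
block.
\end{lemma}

\begin{proof}
Let $P$, $Q$ be projective and $\varphi\in\End(Q)$. By M2 we have
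\[
t_Q(\Phi(P)_Q\,\varphi)=t_{Q\otimes P}((\varphi\otimes1)\mu_{Q,P})
=t_{P\otimes Q}((1\otimes\varphi)\mu_{P,Q})=t_P(\Phi(\varphi)_P).
\]
The case $\varphi=1$ shows that $s$ is symmetric. It depends linearly on
$[P]$, hence also on $[Q]$, so it is well defined on $I$. The general case now
reads
\begin{equation}\label{pair}
t_Q(\Phi(x)_Q\,\varphi)=s(x,[\varphi]),\qquad x\in I.
\end{equation}
If $x$ is in the radical of $s$, then (\ref{pair}) and M2 show that $\Phi(x)$
vanishes on all projectives. So $\Phi(x)=0$, and $x=0$ by M1. This proves (a).
Part (b) is (\ref{pair}) with $\varphi=\Phi(y)_Q$. For (c), let $Q$ be a
nonzero projective in the block. Then $[Q]\neq0$, the characteristic being
zero, so $s(x,[Q])\neq0$ for some $x\in I$.
\end{proof}

\subsection{Blocks and characters}

The algebra $\Hom(\one,L)$ is in general much larger than $\Gr_\Bbbk(\C)$. We
show that the difference disappears after multiplying by projective
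characters.

\begin{lemma}\label{pseudo}
For each $f\in\Hom(\one,L)$ there is a $y\in\Gr_\Bbbk(\C)$ such that
$f\chi(Q)=\chi(y)\chi(Q)$ for all projective objects $Q$.
\end{lemma}

\begin{proof}
Choose a projective presentation
$P'\overset{d}{\to}P\overset{p}{\to}\one\to0$ and an object $X$ for which
$i_X$ is an epimorphism. Then $fp=i_X\gamma$ for some
$\gamma:P\to X^*\otimes X$. Write $\gamma=(1\otimes g)(\coev'_X\otimes1)$ with
$g:X\otimes P\to X$.

Let $U$ be an exact linear functor from $\C$ to finite-dimensional vector
spaces. It is represented by a projective object. By Yoneda's lemma the
natural surjection $U(1\otimes p):U(-\otimes P)\to U$ has a natural section
$\sigma$. Put
\[
\langle U\rangle=\Tr\bigl(U(g)\,\sigma_X\bigr),
\]
the trace being taken on $U(X)$.

We claim that $\langle U\rangle$ does not depend on $\sigma$. By exactness and
Yoneda's lemma, the difference of two sections has the form
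$U(1\otimes d)\tau$ for a natural transformation $\tau:U\to U(-\otimes P')$.
The linear forms
\[
\Hom(P',Y^*\otimes Y)\cong\Hom(Y\otimes P',Y)\to\Bbbk,\qquad
g'\mapsto\Tr(U(g')\tau_Y),
\]
are dinatural in $Y$, by the naturality of $\tau$ and the cyclicity of the
trace. Since $\Hom(P',-)$ preserves colimits, they factor through
$\Hom(P',L)$. The image of $g'=g(1\otimes d)$ in $\Hom(P',L)$ is $fpd=0$. This
proves the claim.

It follows that $\langle U\rangle$ is additive and depends only on the
isomorphism class of $U$. Now $U$ is the direct sum of the functors
$\Hom(P_S,-)$, $S$ simple, with multiplicities $\dim U(S)$. Hence
\begin{equation}\label{bracket}
\langle U\rangle=\sum_Sa_S\dim U(S),\qquad a_S=\langle\Hom(P_S,-)\rangle.
\end{equation}
We take $y=\sum_Sa_S[S]$.

Let $Q$ be projective. Choose a section $j:Q\to P\otimes Q$ of $p\otimes1$,
and put
\[
\varphi=(g\otimes1)(1\otimes j)\in\End(X\otimes Q).
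\]
For a simple object $S'$ consider $U=\Hom(P_{S'},-\otimes Q)$. The morphism
$j$ induces a natural section $\sigma$ for this functor, so $\langle U\rangle$
is the trace of $\varphi$ on $\Hom(P_{S'},X\otimes Q)$. By (\ref{bracket})
this trace is $\sum_Sa_S[S\otimes Q:S']$. Thus $[\varphi]=y[Q]$, and
$\chi(\varphi)=\chi(y)\chi(Q)$.

On the other hand, C2 says that $i_{X\otimes Q}=e(1\otimes i_X\otimes1)$,
where $e:Q^*\otimes L\otimes Q\to L$ braids $L$ to the left and then applies
$m(1\otimes i_Q)$. Therefore
\[
\chi(\varphi)=e\bigl(1\otimes(i_X\gamma\otimes1)j\bigr)\coev'_Q
=e(1\otimes f\otimes1)\coev'_Q=f\chi(Q).
\]
Comparing the two expressions for $\chi(\varphi)$ finishes the proof.
\end{proof}

\begin{theorem}\label{linkage}
Let $\C$ be a modular category in characteristic zero. Then $b\mapsto\xi_b$ is
a bijection from the blocks of $\C$ to the characters of $\Gr(\C)$.
\end{theorem}

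\begin{proof}
The blocks correspond to the characters of the finite-dimensional commutative
algebra $\End(\mathrm{Id})$. Since $\Phi$ is injective, every character of
$\Gr_\Bbbk(\C)$ extends to this algebra. So the map is onto.

Let $z\in\End(\mathrm{Id})$. By M1 and Lemma \ref{pseudo} there is a
$y\in\Gr_\Bbbk(\C)$ such that $z-\Phi(y)$ annihilates $\Phi(I)$. By Lemma
\ref{form}(c), $z-\Phi(y)$ is not invertible on any block. Hence the
eigenvalue of $z$ on each block $b$ is $\xi_b(y)$. Taking $z$ to be a block
idempotent, we see that the $\xi_b$ are distinct.
\end{proof}

\begin{corollary}
Let $\C$ be modular. The transparent objects of $\Cb$ are exactly the images
of the objects of the principal block. The transparent objects of the fusion
category $\F$ are exactly the objects of $\mathrm{sVec}$.
\end{corollary}

\begin{proof}
Let $X$ be a nonnegligible indecomposable in the block $b$. Each $\Phi(Y)$
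acts on $\overline X$ and on $F(\overline X)$ by the scalar $\xi_b(Y)$. If
$\overline X$ is transparent, or if $F(\overline X)$ has a nonzero transparent
summand, this scalar is $\qdim Y$. Then $b$ is the principal block, by the
Theorem. Both statements now follow from Theorems \ref{cosets}(a) and
\ref{fusion}.
\end{proof}

\begin{remark}
Theorem \ref{linkage} fails in characteristic $p$. The double of the cyclic
group of order $p$ then has $p$ blocks, while
$\Gr_\Bbbk=\Bbbk[\mathbb Z/p]$ has one character.
\end{remark}

\subsection{Cyclotomy}

By M3 there is a least positive integer $N$ such that $\theta_S^N=1$ for all
simple objects $S$. Then $\theta^N$ is unipotent on every object. Let
$\zeta_N\in\Bbbk$ be a primitive $N$th root of unity.

\begin{theorem}\label{cyclo}
Let $\C$ be a modular category in characteristic zero. Every character of
$\Gr(\C)$ takes values in $\mathbb Z[\zeta_N]$.
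\end{theorem}

\begin{proof}
By Theorem \ref{linkage} it suffices to consider $\xi_b(X)$ with $X$ simple.
Let $Q$ be an indecomposable projective in the block $b$, and let $P$ be any
projective. In the sphere $|u|^2+|v|^2=2$ of $\mathbb C^2$ consider the link
with components
\[
K_1=\{v=0\},\qquad K_2=\{u=0\},\qquad K_3=\{(e^{iNt},e^{it}):t\in\mathbb R\}.
\]
Orient it so that all linking numbers are positive. Give $K_1$ and $K_2$ the
zero framing, and color $K_1,K_2,K_3$ by $Q,P,X$ respectively. A change in the
framing of $K_3$ multiplies the invariant in M2 by a power of the scalar
$\theta_X$. We compute the invariant in two ways.

First use the fibration $\arg v$, whose axis is $K_1$. It presents
$K_2\cup K_3$ as the closure of the braid on two strands in which $K_3$ winds
$N$ times around $K_2$. This braid acts on $P\otimes X$ as
\[
\mu_{P,X}^N=\theta_{P\otimes X}^N(\theta_P^{-N}\otimes\theta_X^{-N}).
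\]
The two factors commute and are unipotent, so $[\mu_{P,X}^N]=[P][X]$. Cutting
$K_1$ and using Lemma \ref{form}(b), we obtain the value
\[
s([P][X],[Q])=\xi_b(X)\,s([P],[Q]).
\]

Now use the fibration $\arg u$, whose axis is $K_2$. Each page meets $K_1$ in
its center, and meets $K_3$ in $N$ equally spaced points on a circle. So
$K_1\cup K_3$ is the closure of the braid on $N+1$ strands that turns these
points through the angle $2\pi/N$ about the center. Let $\beta$ be its action
on $Q\otimes X^{\otimes N}$. Cutting $K_2$, we obtain the value
$s([P],[\beta])$.

The two presentations can differ only in the framing of $K_3$, by an integer
$a$ that does not depend on $P$. Since $s$ is nondegenerate, we conclude that
\[
[\beta]=\theta_X^{a}\,\xi_b(X)\,[Q].
\]
Compare the coefficients of the simple quotient of $Q$. This gives
\begin{equation}\label{indicator}
\Tr\bigl(\beta\mid\Hom(Q,Q\otimes X^{\otimes N})\bigr)
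=\theta_X^a\,\xi_b(X)\,\dim\End(Q).
\end{equation}

The $N$th power of the rotation braid is the full twist. As $\theta_X^N=1$, we
have
\[
\beta^N=\theta_{Q\otimes X^{\otimes N}}(\theta_Q^{-1}\otimes1).
\]
By naturality of $\theta$, this acts on $\Hom(Q,Q\otimes X^{\otimes N})$ by
$g\mapsto(\theta_Q^{-1}\otimes1)\,g\,\theta_Q$. That operator is unipotent,
because $\theta_Q$ has a single eigenvalue. So the left side of
(\ref{indicator}) is a sum of $N$th roots of unity, and
$\xi_b(X)\in\mathbb Q(\zeta_N)$. Finally $\xi_b(X)$ is an algebraic integer,
since $\Gr(\C)$ has finite rank over $\mathbb Z$.
\end{proof}

\subsection{Frobenius-Perron dimension}

We now remove the hypotheses on the category by passing to Drinfeld centers,
which we denote by $\mathcal Z(-)$. Recall that a finite tensor category is
\textit{unimodular} if the projective cover of $\one$ has socle $\one$. The
center of any finite tensor category is unimodular [ENO2]. A unimodular finite
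ribbon category is spherical, in the sense that its pivotal structure squares
to the Radford isomorphism of [ENO2], and so its center is modular [Sh2].

The construction in the next lemma is the usual ribbon extension, cf. [KT].

\begin{lemma}\label{ribbon}
Let $\mathcal B$ be a unimodular finite braided tensor category. There is a
unimodular finite ribbon category $\widetilde{\mathcal B}$ with an essentially
surjective tensor functor $\widetilde{\mathcal B}\to\mathcal B$.
\end{lemma}

\begin{proof}
Let $u_X:X\to X^{**}$ be the Drinfeld isomorphism. Then
$v_X=(u_{X^*}^*)^{-1}u_X$ is an isomorphism of tensor functors from the
identity to the fourth dual. A pivotal structure $\psi$ comes from a ribbon
structure exactly when $\psi^{**}\psi=v$ [EGNO, 8.9--8.10]. Let
$\widetilde{\mathcal B}$ be the category of pairs $(X,\psi)$, where
$\psi:X\to X^{**}$ satisfies $\psi^{**}\psi=v_X$. It inherits tensor products,
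duals and a braiding from $\mathcal B$, and the morphisms $\psi$ make it a
ribbon category.

Write $\psi=u_X\tau$. The condition on $\psi$ becomes $\tau^2=\kappa_X$, where
$\kappa_X=(u_X^{**}u_X)^{-1}v_X$. Here $\kappa$ is a unit of the
finite-dimensional commutative algebra $\End(\mathrm{Id})$, so it has a square
root in that algebra. An object of $\widetilde{\mathcal B}$ is therefore the
same as an object of $\mathcal B$ with an involution. Hence
$\widetilde{\mathcal B}\simeq\mathcal B\oplus\mathcal B$ as an abelian
category, and the forgetful functor is an equivalence on each summand. The
projective cover of $\one$ lies in the summand containing $\one$, so its socle
is $\one$.
\end{proof}

\begin{theorem}\label{fp}
Let $\mathcal A$ be a finite tensor category over an algebraically closed
field of characteristic zero.\newline
(a) If $\mathcal A$ is braided, then all values of all characters of
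$\Gr(\mathcal A)$ are cyclotomic integers.\newline
(b) In every case, $\FP(X)$ is a cyclotomic integer for all $X\in\mathcal A$.
\end{theorem}

\begin{proof}
(a) Put $\mathcal B=\mathcal Z(\mathcal A)$, and let $\widetilde{\mathcal B}$
be as in the Lemma. A braided category embeds in its center, so we have maps
of commutative rings of finite rank
\[
\Gr(\mathcal A)\hookrightarrow\Gr(\mathcal B)\twoheadleftarrow
\Gr(\widetilde{\mathcal B})\hookrightarrow\Gr(\mathcal Z(\widetilde{\mathcal B})).
\]
A character of the first ring extends to the second, pulls back to the third,
and extends to the fourth. Its values are among those of the resulting
character. Since $\mathcal Z(\widetilde{\mathcal B})$ is modular, Theorem
\ref{cyclo} applies.

(b) Every object of $\mathcal A$ is a subquotient of an object coming from
$\mathcal Z(\mathcal A)$, and tensor functors preserve Frobenius-Perron
dimensions [EO1]. So there is an object $Y$, coming from
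$\mathcal Z(\mathcal A)$, that has every simple object of $\mathcal A$ as a
composition factor. By (a), $\FP(Y)$ lies in a cyclotomic field $K$.

Left multiplication by $[Y]$ on $\Gr(\mathcal A)$ has a matrix with strictly
positive entries. By the Perron-Frobenius theorem, $\FP(Y)$ is a simple
eigenvalue of this matrix. Thus $\FP$ is the only linear form $\phi$ on
$\Gr(\mathcal A)\otimes\mathbb C$ such that $\phi([\one])=1$ and
$\phi([Y]x)=\FP(Y)\phi(x)$ for all $x$. These are linear equations with
coefficients in $K$, so $\FP$ takes values in $K$. The values are algebraic
integers, as before.
\end{proof}

\begin{remark}
No Galois conjugate of $\FP(X)$ exceeds it in absolute value. So the number
theory of [CMS] now applies to nonsemisimple categories as well. For example,
at most five numbers strictly between $2$ and $76/33$ occur as
Frobenius-Perron dimensions in finite tensor categories of characteristic
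zero.
\end{remark}

\section{Quantized coordinate Hopf algebras}

Let $G$ be a simply connected simple algebraic group with weight lattice
$\Lambda$, root lattice $\Lambda_r$, Weyl group $W$ and Coxeter number $h$.
Let $\rho$ be half the sum of the positive roots, and normalize the invariant
form so that short roots have square length $2$. Let $\zeta$ be a root of
unity of order $\ell$. In this section $\C$ is the ribbon category of
finite-dimensional $\Bbbk_\zeta[G]$-comodules. These are the
finite-dimensional type 1 modules over Lusztig's algebra $U_\zeta$ ([APW],
[Lu], [CP]). The category $\C$ is not finite.

\subsection{Arbitrary roots of unity}

\begin{proposition}
The category $\C$ has finite monodromy. Hence $\Cb$ has a ribbon tensor
functor to a ribbon fusion category, and it is generated by its transparent
objects together with finitely many simple comodules.
\end{proposition}

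\begin{proof}
The $R$-matrix is the product of a diagonal part and the quasi-$R$-matrix. The
diagonal part acts on vectors of weights $\lambda$, $\lambda'$ by
$\zeta^{(\lambda,\lambda')}$, for a fixed choice of fractional powers of
$\zeta$. It depends only on the classes of the weights modulo a subgroup of
finite index. The quasi-$R$-matrix is a product over the positive roots of
series in divided powers. The $n$th term of each series has the factor
$(\zeta_\alpha-\zeta_\alpha^{-1})^n[n]_{\zeta_\alpha}!$, where
$\zeta_\alpha=\zeta^{(\alpha,\alpha)/2}$, and this vanishes for $n\geq\ell$.
So the braiding form of $\Bbbk_\zeta[G]$ has finite rank. Now apply 1.1 and
Theorems \ref{finite} and \ref{fusion}.
\end{proof}

\subsection{The reduced Green ring}

Assume now that $\ell>h$ is odd, prime to $|\Lambda/\Lambda_r|$, and prime to
$3$ in type $G_2$. We choose the fractional powers
$\zeta^{(\lambda,\lambda')}$ to be $\ell$th roots of unity. The operators
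$\Phi(Y)$ are defined as in 2.1. On the simple comodule $L(\lambda)$ of
highest weight $\lambda$ one has the standard formulas
\begin{equation}\label{eigen}
\theta=\zeta^{(\lambda+\rho,\lambda+\rho)-(\rho,\rho)},\qquad
\Phi(Y)=\sum_\nu\dim Y_\nu\;\zeta^{2(\nu,\lambda+\rho)}.
\end{equation}

Tilting modules are closed under tensor products and duals. The indecomposable
tilting module of highest weight $\lambda$ is nonnegligible exactly when
$\lambda$ lies in the open fundamental alcove [And]. Let $\T\subseteq\Cb$ be
the image of the tilting modules with weights in $\Lambda_r$. It is a ribbon
fusion category, and $\Gr(\T)$ is the Verlinde ring of the adjoint group.

\begin{theorem}\label{green}
There is a linearly reductive affine supergroup scheme $\mathcal G$ and an
equivalence of ribbon categories
\[
\Cb\simeq\T\boxtimes\Rep(\mathcal G,\epsilon).
\]
Hence the reduced Green ring of $\Bbbk_\zeta[G]$ is the tensor product of the
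Verlinde ring $\Gr(\T)$ and the representation ring of
$(\mathcal G,\epsilon)$.
\end{theorem}

\begin{proof}
Let $\T'\subseteq\Cb$ be the tensor subcategory of objects having trivial
monodromy with all of $\T$. Let $X$ be a nonnegligible indecomposable with
$\overline X\in\T'$, and let $L(\lambda)$ be a composition factor of $X$. If
$Y$ is a tilting module with weights in $\Lambda_r$, then the only eigenvalue
of $\Phi(Y)$ on $X$ is $\qdim Y$. The formal characters of these $Y$ span
$\mathbb Z[\Lambda_r]^W$. By (\ref{eigen}), the homomorphisms
\[
\nu\mapsto\zeta^{2(\nu,\lambda+\rho)},\qquad\nu\mapsto\zeta^{2(\nu,\rho)}
\]
from $\Lambda_r$ to $\Bbbk^\times$ agree on all $W$-invariants, so they are
conjugate under $W$. Our assumptions on $\ell$ then give
\begin{equation}\label{linked}
\lambda+\rho\in W\rho+\ell\Lambda.
\end{equation}

By (\ref{eigen}) and (\ref{linked}) the twist is trivial on $\T'$. So $\T'$ is
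symmetric, and $\T'\simeq\Rep(\mathcal G,\epsilon)$ as in 1.3. If moreover
$\lambda\in\Lambda_r$, then (\ref{linked}) puts $\lambda$ in the dot orbit of
$0$ under the affine Weyl group, because
$\ell\Lambda\cap\Lambda_r=\ell\Lambda_r$. This orbit meets the fundamental
alcove only in $0$. Thus $\one$ is the only simple object of $\T\cap\T'$, and
$\T$ is modular ([Br], [Mu2]).

The rest of the proof is M\"uger's factorization argument [Mu2], which we give
because $\Cb$ is infinite. The tensor product is a ribbon functor
$\T\boxtimes\T'\to\Cb$. It is fully faithful, by duality and the fact that
$\T$ and $\T'$ share only the simple object $\one$. It remains to show that
every simple $X\in\Cb$ is a summand of an object in its image.

Let $U$ run over the simple objects of $\T$. Put $D=\sum_U(\qdim U)^2$, which
is nonzero [ENO1], and let $e=D^{-1}\sum_U\qdim(U)\,\Phi(U)$. The handle slide
identity gives $\mu_{Y,U}(e_Y\otimes1)=e_Y\otimes1$ for all $Y\in\Cb$. It
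follows that $e_Y$ is the projection onto the largest summand $Y'$ of $Y$
lying in $\T'$. Writing $s_{U,Y}=\qtr\mu_{U,Y}$, we get
\[
\qdim(X\otimes Y)'=D^{-1}\sum_Us_{U,X}\,s_{U,Y}.
\]
The map $U\mapsto s_{U,X}/\qdim X$ is a character of $\Gr(\T)$. Since $\T$ is
modular, it equals $U\mapsto s_{U,V}/\qdim V$ for some simple $V\in\T$.
Therefore
\[
\qdim(X\otimes V^*)'=\frac{\qdim X}{\qdim V}\,\qdim(V\otimes V^*)'
=\frac{\qdim X}{\qdim V}\neq0.
\]
So $X\otimes V^*$ has a nonzero summand $T\in\T'$, and $X$ is a summand of
$V\otimes T$.
\end{proof}

\begin{remark}
For $G=SL(2)$ the simple objects of $\T$ are $L(0),L(2),\dots,L(\ell-3)$. By
[Ch] the second factor of the reduced Green ring is generated by $L(\ell-2)$,
whose square is $1$, together with $y=[L(\ell)]$ and
$w^{\pm1}=[\Omega^{\pm1}(L(0))]$. It is the representation ring of
$\mathbb Z/2\times SL(2)\times\mathbb G_m$. We have not determined
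$\mathcal G$ explicitly for groups of higher rank.
\end{remark}

\end{document}
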